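\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\pr}{\mathrm{pr}}
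\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}

\begin{document}

\title[Montgomery's exponent for square-free polynomials]{Montgomery's exponent $1/4$ for square-free polynomials in progressions and short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Montgomery conjectured that the number of square-free integers in a reduced arithmetic progression with $H$ terms differs from its expected value by $O(H^{1/4+\epsilon})$. The same error term is conjectured for short intervals. We prove the analogues of both statements in $\bF_q[t]$ when the characteristic is large in terms of $\epsilon$. For square-free moduli we only need $q$ to be large, and the characteristic is arbitrary. More generally, we obtain the exponent $1/(2r)$ for $r$-free polynomials, and we show that it is optimal. The estimates follow from two geometric statements about the space of factorizations $f=d^rv$ with $f$ in a given class: its cohomology in high degrees is locally constant as the class varies, and the relevant Betti numbers grow at most exponentially in $\deg f$.
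\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main results}
The square-free integers have density $6/\pi^2$, and they are expected to be spread much more evenly than a random set of that density. Montgomery conjectured (see \cite{Cro} and \cite[Section 1.1]{GMRR}) that
$$\#\{x \leq X : x \text{ is square-free},\ x \equiv a \bmod Q\} = \frac{X}{Q}\prod_{p \nmid Q}(1-p^{-2}) + O_{\epsilon}\big((X/Q)^{1/4+\epsilon}\big)$$
whenever $\gcd(a,Q)=1$ and $Q \leq X^{1-\epsilon}$. Gorodetsky, Matom\"aki, Radziwi{\l}{\l} and Rodgers \cite{GMRR} stated the companion conjecture
$$\#\{X < x \leq X+H : x \text{ is square-free}\} = \frac{6H}{\pi^2} + O_{\epsilon}(H^{1/4+\epsilon}) \qquad (X^{\epsilon} \leq H \leq X).$$
In both cases, the error is about the fourth root of the number of terms. Each conjecture implies the Riemann hypothesis.

For $\bF_q[t]$ the Riemann hypothesis is a theorem of Weil, but it falls far short of these predictions. Consider the monic polynomials of degree $n$ in a reduced class modulo a polynomial of degree $m$. Up to a factor exponential in $n$, applying Weil's theorem to each Dirichlet character bounds the error by $q^{(n+m)/4}$. The prediction is $q^{(n-m)/4}$, and the bound $q^{(n+m)/4}$ exceeds the number of terms once $m > 3n/5$. In this paper, we reach the predicted exponent.

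We treat progressions and intervals together. Let $p$ be the characteristic of $\bF_q$, and let $\cM_n$ be the set of monic polynomials of degree $n$ in $\bF_q[t]$. We write $|f| = q^{\deg f}$, and $\varpi$ always denotes a monic irreducible polynomial. Fix $r \geq 2$, and call $f$ \textbf{$r$-free} if no $\varpi^r$ divides it. Given $0 \leq h < n$, a monic polynomial $g$ with $\deg g \leq n-h$, and $A \in \cM_n$, put
$$I(A,g,h) := \{A + gx : x \in \bF_q[t],\ \deg x < h\}.$$
This set has $q^h$ elements. It is a residue class in $\cM_n$ if $\deg g = n-h$, and it is a short interval if $g=1$. The error term is
$$E_r(A,g,h) := \#\{f \in I(A,g,h) : f \text{ is $r$-free}\} - q^h \prod_{\varpi \nmid g}(1-|\varpi|^{-r}).$$

\begin{thm}\label{main1}
Suppose that $A$ is coprime to $g$, and define $\delta$ according to one of the following cases:
\begin{itemize}
\item[(a)] $g$ is square-free of degree $n-h$, and $\delta = 0$;
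\item[(b)] $g=1$ and $p \nmid r$, and $\delta = \lceil h/p \rceil$;
\item[(c)] $g$ is arbitrary and $p \nmid r$, and $\delta = \lfloor n/p \rfloor$.
\end{itemize}
Then
$$|E_r(A,g,h)| \leq (n+1)^2\, 9^n\, q^{\max\left(\frac{h+1}{2r} + \frac{\delta}{2},\ \delta\right)}.$$
In particular, over every finite field, the error term for square-free polynomials in a reduced class modulo a square-free $g$ is at most $(n+1)^2\,9^n q^{(n-\deg g+1)/4}$.
\end{thm}

Since $(n+1)^2 9^n = O(10^n)$, we obtain the conjectured estimates over a fixed large field.

\begin{cor}\label{montgomery}
Let $0<\epsilon<1$. The estimate
$$E_r(A,g,h) = O_q\big((q^h)^{\frac{1}{2r}+\epsilon}\big)$$
holds uniformly for $h \geq \epsilon n$ and $A$ coprime to $g$ in the following situations:
\begin{enumerate}
\item for all residue classes to square-free moduli, if $q \geq 10^{1/\epsilon^2}$;
\item for all sets $I(A,g,h)$, including short intervals and residue classes to arbitrary moduli, if $q \geq 100^{1/\epsilon^2}$ and $p > \max(r, 2/\epsilon^2)$.
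\end{enumerate}
\end{cor}

Indeed, in (1) we have $10^n \leq q^{\epsilon h}$, and in (2) both $10^n$ and $q^{n/p}$ are at most $q^{\epsilon h/2}$. The exponent $1/(2r)$ cannot be lowered over any finite field.

\begin{prop}\label{sharp}
Let $n \geq 3h+8r$. Suppose that $g=1$, or that $g$ is irreducible of degree $n-h$. Then there is $A \in \cM_n$ coprime to $g$ such that
$$|E_r(A,g,h)| \geq \frac{q^{h/(2r)}}{8q^r\sqrt{h+1}}.$$
\end{prop}

\begin{rmk}
The field in Corollary \ref{montgomery} has to be large in terms of $\epsilon$, as in Sawin's theorems on square-root cancellation \cite{Saw21, Saw24}. We do not prove the conjectures for all $\epsilon$ over a single field. For square-free polynomials in short intervals and a fixed odd $p$, case (b) gives an exponent that tends to $\frac14+\frac{1}{2p}$ as $q \to \infty$. This is still smaller than $\frac12$.
\end{rmk}

We now state the geometric result behind Theorem \ref{main1}. Put $m := n-h \geq 1$ and $z := 1/t$. Let $G$ be the smooth connected commutative group of dimension $m$ over $\bF_q$ given by
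$$G(R) := (R[t]/g)^{\times} \times \{u \in R[z]/z^{m-\deg g+1} : u(0)=1\}.$$
A monic polynomial $f$ coprime to $g$ has a class $[f] := (f,\ z^{\deg f}f(1/z)) \in G$, which is multiplicative in $f$. If $A$ is coprime to $g$, then $I(A,g,h)$ is the set of $f \in \cM_n$ of class $[A]$.

Let $k,j \geq 0$ satisfy $rk+j=n$, and put $N := k+j$. Set $r_i := r$ for $1 \leq i \leq k$ and $r_i := 1$ for $k < i \leq N$. Let $Y := (\bA^1 \sm \{g=0\})^N$, and define
$$\pi : Y \to G, \qquad \pi(y) := [f_y], \qquad f_y(t) := \prod_{i=1}^N (t-y_i)^{r_i}.$$
The group $S_k \times S_j$ permutes the coordinates and preserves $\pi$. A superscript $\sgn$ denotes the summand on which $S_k$ acts by the sign character and $S_j$ acts trivially. We fix a prime $\ell \neq p$ and an isomorphism $\Ql \simeq \bC$, and we write $\kappa := \overline{\bF}_q$.

\begin{thm}\label{main2}
In each case of Theorem \ref{main1}, put
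$$w := \max(N-m+\delta+1,\ 2\delta).$$
\begin{enumerate}
\item The sheaf $R^i\pi_!\Ql$ is lisse on all of $G$ for every $i>w$.
\item For every $a \in G(\kappa)$, we have
$$\sum_i \dim H^i_c(\pi^{-1}(a),\Ql)^{\sgn} \leq 2(n+1)9^n.$$
\end{enumerate}
\end{thm}

\begin{rmk}
Here is where the exponent $1/(2r)$ comes from. The sieve for $r$-free polynomials sums $\mu(d)$ over factorizations $f=d^rv$, and the terms with $k=\deg d \leq h/r$ can be evaluated exactly. For larger $k$, we regard the roots of $d$ and of $v$ together as the variables. The fibers of $\pi$ then have expected dimension $N-m = h-(r-1)k < h/r$, so square-root cancellation on them gives $q^{h/(2r)}$. The $L$-functions supply this cancellation on average over the class, and Theorem \ref{main2} transfers it to every class.
\end{rmk}

\subsection{Related works and future directions}
Over $\bZ$, the exponent $1/4$ is known on average in certain ranges; see Hall \cite{Hal}, as well as \cite{GMRR} and its references. Over $\bF_q[t]$, Keating and Rudnick \cite{KR} computed the variance as $q \to \infty$ with $n$ fixed. For an individual class they obtained the error $O_n(q^{h-1})$. For fixed $q$, Carmon and Entin \cite{CE} used a sieve to count square-free polynomials in very short intervals, and Kumchev, McNew and Park \cite{KMP} studied short intervals containing $r$-free polynomials. These sieve results apply to small fields, where Theorem \ref{main1} says nothing. To our knowledge, the exponent $1/4$ for individual classes was not known even in the limit $q \to \infty$.

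The closest works are those of Sawin on short intervals \cite{Saw21} and square-free moduli \cite{Saw24}, which build on Hast and Matei \cite{HM}. They reach the exponent $1/2$ for functions such as $\mu$, $\Lambda$ and the divisor functions, with a loss depending on $p$ for intervals. From them we take the use of spaces of roots and the comparison of fibers by vanishing cycles; the latter goes back to Katz's appendix to \cite{Hoo}. Lemma \ref{casea} is a weighted version of the geometry in \cite{Saw24}, and the first half of Lemma \ref{caseb} is a weighted version of \cite[Lemma 2.3]{Saw21}. Sawin names the lack of a suitable compactification as the obstacle to treating other moduli. We handle them in Section \ref{general} by changing the local coordinate at each point of the modulus.

Our bound for Betti numbers rests on Beilinson's basic lemma \cite[Lemma 3.3]{Bei}. The idea of controlling a perverse sheaf by polar invariants or by its general linear sections appears in \cite{SawB, SFFK, PZZ}. We prove the form that we need, because its constants must be at most exponential in the dimension.

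It would be interesting to remove $\delta$ in cases (b) and (c). Replacing $9^n$ by $q^{o(n)}$ for fixed $q$ seems to require cancellation among Frobenius eigenvalues, which our method does not detect.

\subsection{Organization of the paper}
Section \ref{implication} deduces Theorem \ref{main1} from Theorem \ref{main2}. Section \ref{tools} contains two general results about $\ell$-adic sheaves, which we apply in Section \ref{proof} to prove Theorem \ref{main2}. Section \ref{lower}, which is elementary, proves Proposition \ref{sharp}.

\section{Theorem \ref{main2} implies Theorem \ref{main1}}\label{implication}

\subsection{The sieve}
For $0 \leq k \leq n/r$ and $a \in G(\bF_q)$, put $j = n-rk$ and
$$B_k(a) := \sum_{\substack{d \in \cM_k,\ v \in \cM_j \\ \gcd(dv,g)=1,\ [d^rv]=a}} \mu(d).$$
The indicator function of the $r$-free polynomials is $\sum_{d^r \mid f}\mu(d)$. Hence $I(A,g,h)$ contains exactly $\sum_k B_k([A])$ of them.

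If $j \geq m$, then every class of $G(\bF_q)$ contains exactly $q^{j-m}$ elements of $\cM_j$. Thus $B_k(a) = q^{h-rk}M_k$ for $rk \leq h$, where $M_k$ is defined for all $k \geq 0$ by
\begin{equation}\label{Mk}
\sum_{k \geq 0} M_k u^k = \prod_{\varpi \nmid g}(1-u^{\deg \varpi}) = (1-qu)\prod_{\varpi \mid g}(1-u^{\deg\varpi})^{-1}.
\end{equation}
The main term in the definition of $E_r$ is $\sum_{k \geq 0} q^{h-rk}M_k$. By \eqref{Mk}, we have $\sum_k |M_k|2^{-k} \leq 2^m q$. With $k_0 := \lfloor h/r \rfloor+1$, this gives
$$\sum_{k \geq k_0} q^{h-rk}|M_k| \leq 2^m q \cdot 2^{k_0}q^{h-rk_0} \leq 2^{n+1}.$$
Therefore
\begin{equation}\label{sieve}
|E_r(A,g,h)| \leq 2^{n+1} + \sum_{h/r<k \leq n/r} |B_k([A])|.
\end{equation}

\subsection{The mean square}
Fix $k$ with $h/r<k \leq n/r$, so that $j \leq m-1$. For $a \in G(\bF_{q^\nu})$, let $B_{k,\nu}(a)$ be the same sum formed in $\bF_{q^\nu}[t]$. In the rest of this section, implied constants may depend on everything except $\nu$ and the class or character under consideration. They will not enter the final bound.

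\begin{lem}\label{meansquare}
The average of $|B_{k,\nu}(a)|^2$ over $a \in G(\bF_{q^\nu})$ is $O(q^{\nu(N-m)}+1)$.
\end{lem}

\begin{proof}
For a character $\chi$ of $G(\bF_{q^\nu})$, let $L(u,\chi) := \sum_f \chi([f])u^{\deg f}$, summed over monic $f$ coprime to $g$. Let $L_j(\chi)$ be the coefficient of $u^j$ in $L(u,\chi)$, and let $M_k(\chi)$ be the coefficient of $u^k$ in $1/L(u,\chi)$. By Parseval's identity, the average is
$$\frac{1}{|G(\bF_{q^\nu})|^2}\sum_{\chi}|M_k(\chi^r)L_j(\chi)|^2,$$
and we have $|G(\bF_{q^\nu})| \geq (q^\nu-1)^m$.

For $\chi \neq 1$, Weil's theorem says that $L(u,\chi)$ is a polynomial of degree less than $m$ whose inverse roots have absolute value at most $q^{\nu/2}$ (see \cite{Rhi}). So each $\chi$ with $\chi^r \neq 1$ has $M_k(\chi^r)L_j(\chi) = O(q^{\nu N/2})$. These characters contribute $O(q^{\nu(N-m)})$ in total.

Either $G$ is a torus or $p \nmid r$, so at most $r^m$ characters satisfy $\chi^r=1$. For these, \eqref{Mk} over $\bF_{q^\nu}$ gives $M_k(\chi^r) = O(q^{\nu})$, and trivially $|L_j(\chi)| \leq q^{\nu(m-1)}$. They contribute $O(1)$.
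\end{proof}

\subsection{From the mean square to every class}
The next lemma is a form of the orthogonality relations for trace functions (compare \cite[Chapter 1]{Kat}). We write $t_{V}(a)$ for the trace of Frobenius on a sheaf $V$ at $a \in G(\bF_{q^\nu})$.

\begin{lem}\label{weights}
Let $V_i$ be finitely many mixed lisse $\Ql$-sheaves on $G$, let $T := \sum_i (-1)^i t_{V_i}$, and let $w$ be an integer. Suppose that the average of $|T|^2$ over $G(\bF_{q^\nu})$ is $O(q^{\nu w})$. Then
$$|T(a)| \leq q^{w/2}\sum_i \rank V_i \qquad \text{for every } a \in G(\bF_q).$$
\end{lem}

\begin{proof}
In the Grothendieck group of lisse sheaves, write $\sum_i(-1)^i[V_i] = \sum_\alpha c_\alpha[U_\alpha]$, with distinct irreducible $U_\alpha$ and nonzero integers $c_\alpha$. Then $\sum_\alpha |c_\alpha|\rank U_\alpha \leq \sum_i \rank V_i$. Each $U_\alpha$ is pure of an integer weight \cite[3.4.1]{Del80}, so it suffices to show that these weights are at most $w$.

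Suppose that the largest one is $w'>w$. Let $T'$ be the sum of $c_\alpha t_{U_\alpha}$ over the $U_\alpha$ of weight $w'$. Since $T-T' = O(q^{\nu(w'-1)/2})$, the quantity
$$\Theta_\nu := q^{-\nu(m+w')}\sum_{a \in G(\bF_{q^\nu})}|T'(a)|^2$$
tends to $0$. On the other hand, the trace formula and Deligne's bound \cite[3.3.1]{Del80} give
$$\Theta_\nu = \sum_{\alpha,\beta}c_\alpha c_\beta \tr(\Frob^\nu \mid C_{\alpha\beta}) + O(q^{-\nu/2}).$$
Here $\alpha$ and $\beta$ run over the indices of weight $w'$, and $C_{\alpha\beta}$ is the space of geometric coinvariants of $U_\alpha \otimes U_\beta^\vee$. This tensor product is semisimple and pure of weight $0$. Hence Frobenius acts semisimply on $C_{\alpha\beta}$, with eigenvalues of absolute value $1$. By Schur's lemma, the eigenvalue $1$ occurs once if $\alpha=\beta$ and does not occur otherwise. The Ces\`aro means of $\Theta_\nu$ therefore tend to $\sum_\alpha c_\alpha^2>0$, which is a contradiction.
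\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} given Theorem \ref{main2}]
Keep $k$ as above, and put $\cH^i := (R^i\pi_!\Ql)^{\sgn}$. The map $\pi$ factors through the finite map
$$y \mapsto (d,v) = \Big(\prod_{i \leq k}(t-y_i),\ \prod_{i>k}(t-y_i)\Big).$$
Consider the $\sgn$-part of the space of functions on the fiber over $(d,v)$. It vanishes if $d$ has a repeated root, since each point of the fiber is then fixed by a transposition in $S_k$. Otherwise it is a line. Frobenius acts on this line by the sign of its permutation of the roots of $d$, which is $(-1)^k\mu(d)$. The trace formula gives
$$(-1)^kB_{k,\nu}(a) = \sum_{i \leq w}(-1)^i t_{\cH^i}(a) + \sum_{i>w}(-1)^i t_{\cH^i}(a).$$

The sheaf $\cH^i$ is mixed of weights at most $i$ \cite[3.3.1]{Del80}. So the first sum has absolute value at most $q^{\nu w/2}\sum_{i \leq w}\dim \cH^i_a$. Since $w \geq \max(N-m,0)$, Lemma \ref{meansquare} shows that the second sum has mean square $O(q^{\nu w})$. By Theorem \ref{main2}(1), Lemma \ref{weights} applies to it. Adding the two estimates for $\nu=1$ and using Theorem \ref{main2}(2), we get
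$$|B_k(a)| \leq 2(n+1)9^n q^{w/2}.$$

Since $k \geq (h+1)/r$, we have $N-m+1 = h+1-(r-1)k \leq (h+1)/r$. Hence $w/2$ is at most the exponent in Theorem \ref{main1}. The sum in \eqref{sieve} has at most $n/2$ terms, and $2^{n+1} \leq (n+1)9^n$. The theorem follows.
\end{proof}

\section{Vanishing cycles and linear sections}\label{tools}

In this section and the next, all varieties are over $\kappa$, and points are $\kappa$-points unless stated otherwise.

\subsection{Symmetries and vanishing cycles}
In this subsection, $\Yb$ is any smooth proper irreducible variety of dimension $N$, and $Y \subset \Yb$ is a dense open subset. We let $\pi : Y \to G$ be any morphism to a smooth irreducible variety of dimension $m \geq 1$. Put $Z := \Yb \times G$, and let $Z_0 \subset Z$ be the graph of $\pi$, which is locally closed.

A \textbf{symmetry} at $(y,a) \in Z$ is a morphism $\alpha : \Omega \to Z$, defined on an open neighborhood $\Omega$ of $((y,a),0)$ in $Z \times \bA^1$, such that $\alpha(\cdot,0)$ is the identity and
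$$\alpha^{-1}(Z_0) = \Omega \cap (Z_0 \times \bA^1)$$
as sets. Its \textbf{velocity} is the derivative of $s \mapsto \pr_G\,\alpha((y,a),s)$ at $s=0$, a vector in $T_aG$. We call $y$ \textbf{bad for $a$} if $(y,a)$ lies in the closure of $Z_0$ and the velocities of the symmetries at $(y,a)$ do not span $T_aG$.

\begin{prop}\label{lisse}
Let $\delta \geq 0$ be an integer. Suppose that, for every $a \in G$, the points that are bad for $a$ lie in a closed subset of $\Yb$ of dimension at most $\delta$. Then $R^i\pi_!\Ql$ is lisse for $i > w := \max(N-m+\delta+1,\ 2\delta)$.
\end{prop}

\begin{proof}
Let $\cF$ be the constant sheaf $\Ql$ on $Z_0$, extended by zero to $Z$. Then $R\pr_{G*}\cF = R\pi_!\Ql$. Fix $a \in G$. Choose a morphism $\Spec\kappa[[\tau]] \to G$ sending the closed point to $a$ and the generic point to the generic point of $G$. To get one, send local parameters at $a$ to algebraically independent power series without constant term. Let $\bar\eta$ be a geometric generic point of this trait. Let $R\Psi$ and $R\Phi$ be the nearby and vanishing cycles of $\cF$ after this base change; they are complexes on $\Yb$.

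We first show that $R\Phi$ vanishes at every $y$ that is not bad. This is clear if $(y,a)$ is outside the closure of $Z_0$. Otherwise, compose $m$ symmetries whose velocities form a basis, each with its own parameter. We obtain $\alpha : \Omega \to Z$ with $\Omega$ open in $Z \times \bA^m$. Consider also
$$\alpha' := (\pr_Z,\ \pr_G \circ \alpha) : \Omega \to Z \times G.$$
Both $\alpha$ and $\alpha'$ are smooth at $((y,a),0)$, and $\alpha^*\cF \simeq \alpha'^*(\cF \boxtimes \Ql)$. They are morphisms over $G$ if we use $\pr_G \circ \alpha$ on $\Omega$ and the last projection on $Z \times G$. The constant family $\cF \boxtimes \Ql$ is universally locally acyclic over $G$ \cite[Th.\ finitude, 2.16]{Del77}. Vanishing cycles commute with smooth pullback, so $R\Phi_y=0$.

Next, put $D := N-m$. The generic fiber of $\pi$ has dimension at most $D$, and is empty if $D<0$. Nearby cycles are right exact for the perverse $t$-structure \cite[4.4.2]{BBD}, so the support of $R^i\Psi$ has dimension at most $D-i$. For $i \geq 0$, the sheaf $R^i\Phi$ is a quotient of $R^i\Psi$. Its support thus has dimension at most $\min(\delta,D-i)$, and $H^e(\Yb,R^i\Phi)=0$ for $e>\delta+D-i$. The only other cohomology sheaf is $R^{-1}\Phi$, which has no cohomology above degree $2\delta$. It follows that $H^i(\Yb,R\Phi)=0$ for $i \geq w$.

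Let $i>w$ and $\cH := R^i\pi_!\Ql$. By the long exact sequence of vanishing cycles, the specialization map $\cH_a \to \cH_{\bar\eta}$ is bijective. Let $u : G_0 \hookrightarrow G$ be a dense open subset on which $\cH$ is lisse. The specialization map factors as
$$\cH_a \to (u_*u^*\cH)_a \hookrightarrow \cH_{\bar\eta},$$
where the middle term is the space of invariants of the local monodromy at $a$. So this monodromy is trivial and the first map is bijective. As this holds for every $a$, the sheaf $\cH \simeq u_*u^*\cH$ is lisse.
\end{proof}

\subsection{Linear sections of perverse sheaves}
Let $K \in D^b_c(\bP^n,\Ql)$. For a locally closed subset $V$, let $K_V$ denote the extension by zero of $K|_V$. For a hyperplane $H$ with complement $u : \bP^n \sm H \hookrightarrow \bP^n$, put $K^H := Ru_*u^*K$. If $K$ is perverse, then so are $K^H$ and $K_{\bP^n \sm H}$, because $u$ is affine \cite[4.1.3]{BBD}. The word ``general'' refers to a dense open subset of the relevant parameter space.

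Let $\chi^{(c)}(K)$ be the Euler characteristic of $K$ on a general linear subspace of codimension $c$, with $\chi^{(c)}=0$ for $c>n$. Define
$$\gamma_c(K) := (-1)^c\big(\chi^{(c)}(K) - 2\chi^{(c+1)}(K) + \chi^{(c+2)}(K)\big).$$
These numbers are additive in distinguished triangles. For a general $L$ of codimension $e$, we have $\gamma_c(K_L[-e]) = \gamma_{c+e}(K)$. For a perverse sheaf $\cP$, put
$$\beta(\cP) := \sum_{c \geq 0}(c+1)\gamma_c(\cP).$$

\begin{prop}\label{linear}
For every perverse sheaf $\cP$ on $\bP^n$ and every linear subspace $\Lambda \subset \bP^n$, we have
$$\sum_i \dim H^i(\Lambda,\cP) \leq \beta(\cP).$$
\end{prop}

Call a hyperplane $\iota : H' \hookrightarrow \bP^n$ \textbf{transversal} to $K$ if the purity map $\iota^*K(-1)[-2] \to \iota^!K$ is an isomorphism. The cone of $K \to K^{H'}$ is then $K_{H'}(-1)[-1]$. We use three facts.

\begin{itemize}
\item[(T1)] A general $H'$ is transversal to $K$. If $K_b$ are the fibers of a complex on $\bP^n \times B$ with $B$ irreducible, then $H'$ is transversal to $K_b$ for a general pair $(b,H')$. Indeed, purity holds for the universal hyperplane, which is smooth over $\bP^n \times B$. It passes to general fibers by generic base change \cite[Th.\ finitude, 1.9]{Del77}.

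\item[(T2)] If $H'$ is transversal to a perverse sheaf $\cP$, then $\cP_{H'}[-1]$ is perverse. Indeed, $\iota^*\cP[-1]$ lies in perverse degrees $0$ and $1$, while $\iota^!\cP[1]$ lies in perverse degrees $-1$ and $0$.

\item[(T3)] Let $H$ be a hyperplane, and let $H'$ be transversal to $K$ and $K_H$. Then
$$(K^{H'})_H \simeq (K_H)^{H'} \qquad\text{and}\qquad (K^{H'})_{\bP^n \sm H} \simeq (K_{\bP^n \sm H})^{H'}.$$
Indeed, $H'$ is also transversal to $K_{\bP^n \sm H}$, so $(K_{\bP^n \sm H})^{H'}$ vanishes on $H$. The complex $(K_H)^{H'}$ vanishes outside $H$. Both claims follow from the triangle $(K_{\bP^n \sm H})^{H'} \to K^{H'} \to (K_H)^{H'}$.
\end{itemize}

The first assertion of the next lemma is a form of Beilinson's basic lemma.

\begin{lem}\label{basic}
Let $\cP$ be perverse. For a general pair of hyperplanes $(H,H')$, the cohomology $H^*_c(\bP^n \sm H,\cP^{H'})$ is concentrated in degree $0$ and has dimension $\gamma_0(\cP)$. Moreover, $\gamma_c(\cP) \geq 0$ for all $c$, and $\sum_i \dim H^i(\bP^n,\cP) \leq \beta(\cP)$.
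\end{lem}

\begin{proof}
By (T3), we have $R\Gamma_c(\bP^n \sm H,\cP^{H'}) \simeq R\Gamma(\bP^n \sm H',\cP_{\bP^n \sm H})$. By Artin's vanishing theorem \cite[4.1.1, 4.1.2]{BBD}, the left side lies in degrees $\geq 0$ and the right side lies in degrees $\leq 0$. The triangle
\begin{equation}\label{triangle}
R\Gamma_c(\bP^n \sm H,\cP) \to R\Gamma_c(\bP^n \sm H,\cP^{H'}) \to R\Gamma_c(\bP^n \sm H,\cP_{H'})(-1)[-1]
\end{equation}
shows that the Euler characteristic is $(\chi^{(0)}-\chi^{(1)})-(\chi^{(1)}-\chi^{(2)}) = \gamma_0$. So $\gamma_0(\cP) \geq 0$. Applying this to $\cP_L[-c]$ for a general $L$ of codimension $c$ gives $\gamma_c(\cP) \geq 0$.

By \eqref{triangle} and induction on the dimension of the support, the total dimension of $H^*_c(\bP^n \sm H,\cP)$ is at most $\sum_c \gamma_c(\cP)$ for general $H$. A second induction, using the long exact sequence of the pair $(\bP^n,H)$, gives
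$$\sum_i \dim H^i(\bP^n,\cP) \leq \sum_c\gamma_c(\cP) + \beta(\cP_H[-1]) = \beta(\cP).$$
\end{proof}

\begin{lem}\label{special}
Let $H_0$ be any hyperplane. If $\cP$ and $\cQ := \cP_{H_0}[-1]$ are both perverse, then $\gamma_c(\cQ) \leq \gamma_{c+1}(\cP)$ for all $c \geq 0$.
\end{lem}

\begin{proof}
Replacing $\cP$ by $\cP_L[-c]$ for a general $L$ of codimension $c$, we may assume that $c=0$. Fix a general pair $(H,H')$, and consider the variety of pairs $(x,H_1)$, where $H_1$ is a hyperplane and $x \in H_1 \sm H$. Its projection $p_1$ to $\bP^n \sm H$ is smooth of relative dimension $n-1$. Its projection $p_2$ to the dual projective space is affine. By Artin's theorem,
$$C := Rp_{2!}\,p_1^*\cP^{H'}[n-1]$$
lies in perverse degrees $\geq 0$.

Let $u$ be the inclusion of a dense open set on which the cohomology sheaves of $C$ are lisse, and let $\iota$ be the inclusion of its complement. The complement has dimension less than $n$, so $\iota^!C$ lies in ordinary degrees $>-n$. Hence the ordinary cohomology sheaf $\cH^{-n}(C)$ embeds in $u_*u^*\cH^{-n}(C)$. In particular, each of its stalks has dimension at most its generic rank.

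If $H'$ is transversal to $\cP$ and $\cP_{H_1}$, then (T3) gives
$$\cH^{-n}(C)_{H_1} = H_c^{-1}(H_1 \sm H,\cP^{H'}) \simeq H^0_c\big(\bP^n \sm H,(\cP_{H_1}[-1])^{H'}\big).$$
For $H_1=H_0$, this space has dimension $\gamma_0(\cQ)$ by Lemma \ref{basic}. For a general triple $(H,H',H_1)$, the proof of that lemma applies to $\cP_{H_1}[-1]$ by (T1). It gives the dimension $\gamma_0(\cP_{H_1}[-1]) = \gamma_1(\cP)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
For any complex $K$, put $\beta(K) := \sum_i\beta({}^p\cH^i(K))$. On perverse sheaves, $\beta$ is additive and nonnegative. Hence it is subadditive in distinguished triangles. By Lemma \ref{basic}, it bounds $\sum_i\dim H^i(\bP^n,K)$. Since $\Lambda$ is an intersection of hyperplanes, it suffices to prove that $\beta(K_{H_0}) \leq \beta(K)$ for every hyperplane $H_0$.

By subadditivity, we may assume that $K=\cP$ is a simple perverse sheaf. If it is supported on $H_0$, there is nothing to prove. Otherwise, $\cP_{\bP^n \sm H_0} \to \cP$ is a nonzero map of perverse sheaves, so it is surjective. Its kernel is $\cP_{H_0}[-1]$, which is therefore perverse. Lemma \ref{special} gives $\beta(\cP_{H_0}) \leq \sum_c (c+1)\gamma_{c+1}(\cP) \leq \beta(\cP)$.
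\end{proof}

\section{Proof of Theorem \ref{main2}}\label{proof}

\subsection{Setup and goal}
We return to the map $\pi : Y \to G$ of the introduction and take $\Yb := (\bP^1)^N$. Let $\fm = \sum_{P \in S} n_P P$ be the sum of the divisor of zeros of $g$ and $(m-\deg g+1)\infty$, where $S$ is the support. Then $\deg\fm = m+1$ and $Y = (\bP^1 \sm S)^N$. Moreover,
$$G \simeq \cO_{\fm}^{\times}/\Gm,$$
where $\cO_{\fm}$ is the ring of functions on the finite scheme $\fm$.

\medskip

\textbf{Goal.} For the first part of Theorem \ref{main2}, we show that the bad points for each $a \in G$ lie in a closed set of dimension at most $\delta$. For the second part, we express the fibers of $\pi$ through linear sections of one perverse sheaf, and we estimate its invariant $\beta$.

\subsection{Square-free moduli}
Assume case (a). Then $\fm$ is reduced and $G = \Gm^S/\Gm$. For suitable linear forms $\lambda_P$ on $\bP^1$ vanishing at $P$, we have $\pi(y) = (\prod_i\lambda_P(y_i)^{r_i})_{P \in S}$.

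Write $r_i = p^{e_i}r_i'$ with $p \nmid r_i'$. Let $\lambda_{i,P}$ be obtained by raising the coefficients of $\lambda_P$ to the power $p^{e_i}$. For fixed $i$, these forms have distinct zeros, which make up a set $T_i$. The map $\pi$ is the composite of the finite universal homeomorphism $(y_i) \mapsto (y_i^{p^{e_i}})$ and
$$\pi' : Y' := \prod_i(\bP^1 \sm T_i) \to G, \qquad \pi'(y) := \Big(\prod_i \lambda_{i,P}(y_i)^{r_i'}\Big)_{P \in S}.$$
Thus $R\pi_!\Ql \simeq R\pi'_!\Ql$.

\begin{lem}\label{casea}
For the map $\pi'$ and any $a \in G$, only finitely many points of $\Yb$ are bad.
\end{lem}

\begin{proof}
Identify the cotangent space of $G$ at $a$ with the space of $c=(c_P) \in \kappa^S$ such that $\sum_P c_P=0$. For such a vector, $\omega_i(c) := \sum_P c_P\dlog\lambda_{i,P}$ is a global section of the line bundle $\Omega^1_{\bP^1}(T_i)$. Let $\Sigma$ be the set of $y \in \Yb$ with the following two properties:
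\begin{itemize}
\item $(y,a)$ lies in the closure of the graph of $\pi'$;
\item for some $c \neq 0$, each $\omega_i(c)$ vanishes at $y_i$ as a section of $\Omega^1_{\bP^1}(T_i)$.
\end{itemize}
This set is closed, because $c$ can be taken in a projective space.

We claim that every bad point $y$ lies in $\Sigma$. Fix $i$, and choose an affine coordinate $x$ on the $i$-th factor, centered at $y_i$. Move this coordinate by $x_s := x+s$ if $y_i \notin T_i$, and by $x_s := (1+s)x$ if $y_i \in T_i$. Each ratio $u_P := \lambda_{i,P}(x_s)/\lambda_{i,P}(x)$ is a unit near $x=s=0$. Multiplying the $G$-coordinate by $(u_P^{r_i'})_P$ at the same time gives a symmetry. Its velocity pairs with $c$ to give $r_i'$ times the value of $\omega_i(c)$ at $y_i$, in the frame $dx$ or $dx/x$ respectively. This proves the claim.

Now suppose that $y \in \Sigma \sm Y'$. By the first property, the vector $(\prod_i\lambda_{i,P}(y_i)^{r_i'})_P$ is a scalar multiple of a representative of $a$. One entry is zero, so all entries are zero. Thus for each $P$ there is an $i$ with $\lambda_{i,P}(y_i)=0$. The value of $\omega_i(c)$ at this $y_i$ is its residue $c_P$. So $c=0$, which is a contradiction. Hence the proper variety $\Sigma$ lies in the affine variety $Y'$, and it is finite.
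\end{proof}

\subsection{Arbitrary moduli and short intervals}\label{general}
Assume now that $p \nmid r$, and fix $a \in G$. Since $n \geq m$, there is a monic $A \in \kappa[t]$ of degree $n$ and class $a$. For $y \in \Yb$, let $\psi_y$ be a rational function whose divisor is $\sum_i r_i(y_i)$ minus the divisor of zeros of $A$. It is unique up to a scalar. For $y \in Y$, its class in $\cO_\fm^\times/\Gm$ is $\pi(y)a^{-1}$. Put
$$\theta_y := \dlog\psi_y \qquad\text{and}\qquad N_P := \ord_P\psi_y = \sum_{i :\, y_i=P}r_i \quad (P \in S).$$

Near a given point of $\Yb$, we may change the coordinate $t$ on $\bP^1$ so that the points of $S$ and all the $y_i$ are finite. We call this a \textbf{finite chart}; finitely many of them cover $\Yb$. In such a chart, we take
$$\psi_y = \frac{1}{B(t)}\prod_i(t-y_i)^{r_i},$$
where $B$ is a fixed polynomial with no zero in $S$.

\begin{lem}\label{badpoints}
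Let $y$ be bad for $a$. If $y \in Y$, then $\pi(y)=a$. If $y \notin Y$, then $N_P \geq n_P$ for all $P \in S$. In both cases, there is a nonzero rational $1$-form $\omega$ with polar divisor at most $\fm$ such that
\begin{enumerate}
\item $\omega$ vanishes at every $y_i \notin S$;
\item $\ord_P\theta_y + \ord_P\omega \geq -1$ for every $P \in S$.
\end{enumerate}
\end{lem}

\begin{proof}
Work in a finite chart, and translate $G$ by $a^{-1}$. The graph now consists of the pairs $(x,b) \in Y \times G$ such that $\psi_x$ is proportional to $b$ modulo $\fm$, and we study the point $(y,1)$. Proportionality is a closed condition, so $\psi_y$ is congruent to a constant modulo $\fm$. If $y \in Y$, this says that $\pi(y)=a$. If $y \notin Y$, then $\psi_y$ vanishes at a point of $S$. The constant is then zero, so $N_P \geq n_P$ for all $P$.

The tangent space $\cO_\fm/\kappa$ of $G$ at $1$ is dual to $H^0(\bP^1,\Omega^1(\fm))$ under the pairing $\sum_{P \in S}\Res_P(\xi\omega)$. Choose $\omega \neq 0$ annihilating all velocities. We construct two kinds of symmetries.

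First, suppose that $y_i \notin S$. Replace $x_i$ by $x_i+s$, and multiply $b$ by $((t-x_i-s)/(t-x_i))^{r_i}$. This is a symmetry with velocity $-r_i/(t-y_i)$. By the residue theorem, its pairing with $\omega$ is $r_i(\omega/dt)(y_i)$. This proves (1).

Second, fix $P \in S$, and translate $t$ so that $P=0$. Let $J := \{i : y_i=0\}$. For an integer $c \geq 1$, consider the polynomials
$$\phi_s(t) := t+st^c \qquad\text{and}\qquad D_s(t,t') := \frac{\phi_s(t)-\phi_s(t')}{t-t'}.$$
For $x$ near $y$, define $\tilde x_i := \phi_s(x_i)$ for $i \in J$ and $\tilde x_i := x_i$ otherwise. Near $(y,0)$, we have $x \in Y$ if and only if $\tilde x \in Y$, because $\phi_s(x_i)/x_i$ is a unit for $i \in J$. Put $\rho_x(t) := B(t)^{-1}\prod_{i \notin J}(t-x_i)^{r_i}$, and define
$$u(t) := \frac{\rho_x(\phi_s(t))}{\rho_x(t)}\prod_{i \in J}D_s(t,x_i)^{r_i}, \qquad \tilde u(t) := \prod_{i \in J}\Big(\frac{t-\tilde x_i}{t-x_i}\Big)^{r_i}.$$
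Then
\begin{equation}\label{transform}
\psi_{\tilde x}\circ\phi_s = u\,\psi_x \qquad\text{and}\qquad \psi_{\tilde x} = \tilde u\,\psi_x.
\end{equation}
For $(x,s)$ near $(y,0)$, the function $u$ is a unit at $P$, and $\tilde u$ is a unit at every other $Q \in S$. Their jets at these points depend regularly on $(x,s)$, even when $x \notin Y$. Also, $\phi_s$ induces an automorphism of $\kappa[t]/t^{n_P}$. For $b=(b_Q)_{Q \in S} \in \cO_\fm^\times$, define
$$\tilde b_P := (u\,b_P)\circ\phi_s^{-1} \qquad\text{and}\qquad \tilde b_Q := \tilde u\,b_Q \quad (Q \neq P).$$
The map $b \mapsto \tilde b$ is bijective and commutes with scalars, so it descends to $G$. For $x \in Y$, it sends the class of $\psi_x$ to the class of $\psi_{\tilde x}$, by \eqref{transform}. Hence $(x,b,s) \mapsto (\tilde x,\tilde b)$ is a symmetry.

At $x=y$, we have $\tilde u=1$ and
$$u = (1+st^{c-1})^{N_P}\,\frac{\rho_y(t+st^c)}{\rho_y(t)} = 1 + s\,t^c\,\frac{\theta_y}{dt} + O(s^2).$$
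So the velocity is $t^c\theta_y/dt$ at $P$ and zero at the other points of $S$. Thus $\Res_P(t^c(\theta_y/dt)\,\omega)=0$ for all $c \geq 1$, which proves (2).
\end{proof}

To count dimensions, we divide the bad points into finitely many \textbf{types}. The type records which $y_i$ coincide, which of them equal each $P \in S$, and the polar divisor $\fn = \sum_P e_PP \leq \fm$ of a chosen form $\omega$ as in Lemma \ref{badpoints}. A point of a given type is determined by its distinct coordinates $x_1,\dots,x_\sigma$ outside $S$. Let $m_\alpha$ be the sum of the $r_i$ with $y_i=x_\alpha$. The form $\omega$ has $\deg\fn-2$ zeros, so
\begin{equation}\label{count}
\sigma \leq \deg\fn-2 \leq m-1 \qquad\text{and}\qquad \sum_\alpha m_\alpha + \sum_{P \in S}N_P = n.
\end{equation}

\begin{lem}\label{casec}
The points that are bad for $a$ lie in a closed set of dimension at most $\lfloor n/p \rfloor$.
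\end{lem}

\begin{proof}
Fix a type and a finite chart. Let $x'$ be the tuple of those $x_\alpha$ with $p \nmid m_\alpha$, and let $x''$ be the tuple of the others. The length of $x''$ is at most $\frac1p\sum_\alpha m_\alpha$. On tuples of distinct points outside $S$, consider the map
$$\Xi : x' \mapsto \prod_{p \nmid m_\alpha}(t-x_\alpha)^{m_\alpha} \in \cO_\fn^\times/\Gm.$$
A vector in the kernel of its differential gives a congruence $\sum_\alpha c_\alpha/(t-x_\alpha) \equiv c_0$ modulo $\fn$. Clearing denominators, we get a polynomial of degree at most $\sigma<\deg\fn$ that vanishes on $\fn$. So all the $c_\alpha$ are zero. Thus $\Xi$ is unramified and has finite fibers.

Suppose that $y \in Y$. Then $\pi(y)=a$, so $x''$ determines $\Xi(x')$. This condition defines a set of dimension at most $\frac1p\sum_\alpha m_\alpha = n/p$.

Suppose that $y \notin Y$, and let $P$ lie in the support of $\fn$. Lemma \ref{badpoints} gives $\ord_P\theta_y \geq e_P-1 \geq 0$. The residue of $\theta_y$ at $P$ is $N_P$, so $p \mid N_P$. The unit $(t-P)^{-N_P}\psi_y$ therefore has logarithmic derivative $\theta_y$, and its derivative vanishes to order at least $e_P-1$. Hence, modulo $(t-P)^{e_P}$, it lies in the group of units that are polynomials in $(t-P)^p$. Since $e_P \leq n_P \leq N_P$ and $p \mid N_P$, this group has dimension
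$$\lceil e_P/p \rceil \leq N_P/p.$$
For fixed $x''$, these conditions confine $\Xi(x')$ to a coset of a subgroup of dimension at most $\frac1p\sum_PN_P$. By \eqref{count}, they define a set of dimension at most $n/p$.
\end{proof}

\begin{lem}\label{caseb}
If $g=1$, the points that are bad for $a$ lie in a closed set of dimension at most $\lceil h/p \rceil$.
\end{lem}

\begin{proof}
We use the original coordinate, so that $\fm=(m+1)\infty$. We need two observations.

First, the dimension of a nonempty common level set of homogeneous polynomials of positive degree on a closed affine cone is at most the dimension of their common zero set on that cone. To see this, intersect the projective closure of the level set with the hyperplane at infinity.

Second, consider at most $e$ distinct elements of $\kappa$, counted with positive multiplicities. If their first $e$ power sums vanish, then the multiplicity of each nonzero element is divisible by $p$. This follows from the Vandermonde determinant.

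A bad point in $Y=\bA^N$ has at most $m-1$ distinct coordinates and satisfies $\pi(y)=a$. By the first observation, it suffices to bound the dimension of this locus when $a=1$, that is, when
$$\prod_i(1-y_iz)^{r_i} \equiv 1 \pmod{z^{m+1}}.$$
Taking the logarithmic derivative shows that the first $m$ weighted power sums vanish. By the second observation, the product is a polynomial in $z^p$. Such polynomials have $\lfloor n/p \rfloor-\lfloor m/p \rfloor \leq \lceil h/p \rceil$ free coefficients, and each comes from finitely many $y$.

Now fix a type of bad points outside $Y$, with $\fn=e\cdot\infty$. Up to a scalar,
$$\psi_y = \frac{z^{N_\infty}\prod_\alpha(1-x_\alpha z)^{m_\alpha}}{z^nA(1/z)}.$$
The condition $\ord_\infty\theta_y \geq e-1$ prescribes $\sum_\alpha m_\alpha x_\alpha^c$ for $1 \leq c \leq e-1$. By the first observation, it suffices to bound the dimension of the common zero set of these power sums in $\bA^\sigma$. Since $\sigma \leq e-2$, the second observation applies to each point of this set, after grouping equal coordinates. So the point has at most $\frac1p\sum_\alpha m_\alpha$ distinct nonzero coordinates. Finally, $\sum_\alpha m_\alpha = n-N_\infty < h$, because $N_\infty \geq m+1$. The dimension is therefore at most $h/p$.
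\end{proof}

\subsection{Euler characteristics}
Regard $\bP^n$ as the space of nonzero binary forms of degree $n$ up to scalars. The map $y \mapsto f_y$ extends to a finite morphism $F : (\bP^1)^N \to \bP^n$, so
$$\cP := (F_*\Ql[N])^{\sgn}$$
is a perverse sheaf. Here we make no assumption on $p$.

\begin{lem}\label{euler}
We have $\beta(\cP) \leq (n+1)9^n$.
\end{lem}

\begin{proof}
Write $r=p^er'$ with $p \nmid r'$. Raising $y_1,\dots,y_k$ to the power $p^e$ is an equivariant universal homeomorphism. So, without changing $\cP$, we may replace $F$ by the morphism
$$F(y) = \prod_{i \leq k}(t^{p^e}-y_i)^{r'}\prod_{i>k}(t-y_i).$$
This morphism is defined over $\bZ$, and $F^*\cO(1) = \cO(r',\dots,r',1,\dots,1)$.

We first check that $F^{-1}(L)$ is smooth of dimension $N-c$ for a general $L$ of codimension $c \leq N$. At a given point, we may assume that all $y_i$ are finite, after a change of coordinate on $\bP^1$. The logarithmic partial derivatives of $F$ are then $-r'/(t^{p^e}-y_i)$ and $-1/(t-y_i)$. By uniqueness of partial fractions, the rank of $dF$ at $y$ is the number $\rho$ of distinct polynomials among these $N$ denominators. The locus with a given value of $\rho$ has dimension $\rho$. Consider the $c$-tuples of linear forms that vanish at $F(y)$ and have dependent differentials at $y$. They form a set of codimension $c+\max(\rho-c+1,0)>\rho$. So a general tuple has this property for no $y$, as required.

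Over $\bZ_{(p)}$, the $L$ for which $F^{-1}(L)$ is smooth of this dimension form an open subset of the Grassmannian. It is connected and meets both fibers. By smooth and proper base change, we may therefore compute the equivariant Euler characteristic of $F^{-1}(L)$ over $\bC$.

Let $\tau \in S_k \times S_j$ have $s_1$ cycles on the first block and $s_2$ cycles on the second, and put $s=s_1+s_2$. Give a cycle of length $l$ the weight $r'l$ in the first block and the weight $l$ in the second. Call these weights $w_1,\dots,w_s$. Over $\bC$, the Lefschetz number of $\tau$ on $F^{-1}(L)$ is the Euler characteristic of its fixed locus. By Bertini's theorem, this locus is a smooth intersection of $c$ divisors of class $\eta := \sum_i w_i\xi_i$ in $(\bP^1)^s$, where $\xi_i$ is the point class of the $i$-th factor. Its Euler characteristic is
$$\int_{(\bP^1)^s}\prod_{i=1}^s(1+2\xi_i)\Big(\frac{\eta}{1+\eta}\Big)^c.$$
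This formula also holds for $c>s$, when the locus is empty. Taking the second difference in $c$ replaces the last factor by
$$\frac{\eta^c}{(1+\eta)^{c+2}} = \sum_{b \geq c}(-1)^{b-c}\binom{b+1}{c+1}\eta^b.$$
We have
$$\int\eta^b\prod_i(1+2\xi_i) = 2^{s-b}\,b!\sum_{|J|=b}\ \prod_{i \in J}w_i \qquad\text{and}\qquad \sum_{c \geq 0}(c+1)\binom{b+1}{c+1} = (b+1)2^b,$$
where $J$ runs over subsets of $\{1,\dots,s\}$. By the formula for the projector onto the $\sgn$-part, $\beta(\cP)$ is therefore at most the average over $\tau$ of
$$2^s\sum_J(|J|+1)!\prod_{i \in J}w_i \ \leq\ 2^s(s+1)!\prod_{i=1}^s(1+w_i) \ \leq\ (N+1)\,s_1!\,s_2!\prod_{i=1}^s 4(1+w_i).$$

The average of the last expression factors over the two blocks. There are $k!/(l_1\cdots l_{s_1})$ ways to choose a permutation in $S_k$ together with an ordering of its cycles so that their lengths are $l_1,\dots,l_{s_1}$. Hence the first block contributes
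$$\sum_{s_1}\ \sum_{\substack{l_1+\dots+l_{s_1}=k \\ l_i \geq 1}}\ \prod_{i=1}^{s_1}\frac{4(1+r'l_i)}{l_i} \ \leq\ \sum_{s_1}\binom{k}{s_1}(4r+4)^{s_1} = (4r+5)^k \leq 9^{rk}.$$
The same computation with $r=1$ bounds the contribution of the second block by $9^j$. Since $rk+j=n$ and $N \leq n$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

\begin{proof}[Proof of Theorem \ref{main2}]
Part (1) can be checked over $\kappa$. It follows from Proposition \ref{lisse}, applied to $\pi'$ in case (a) and to $\pi$ in cases (b) and (c). The hypothesis of that proposition holds by Lemmas \ref{casea}, \ref{caseb} and \ref{casec}, respectively.

For part (2), the monic polynomials of degree $n$ and class $a$ form an affine subspace of $\bP^n$. Write it as $\Lambda \sm \Lambda'$, where $\Lambda$ is its closure and $\Lambda'$ is the part at infinity. Then $\pi^{-1}(a) = F^{-1}(\Lambda \sm \Lambda')$ for the original map $F(y)=f_y$, so
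$$H^i_c(\pi^{-1}(a),\Ql)^{\sgn} = H^{i-N}_c(\Lambda \sm \Lambda',\cP).$$
By Proposition \ref{linear} for $\Lambda$ and $\Lambda'$, the total dimension is at most $2\beta(\cP)$. Lemma \ref{euler} completes the proof.
\end{proof}

\section{Proof of Proposition \ref{sharp}}\label{lower}

We apply Bessel's inequality to additive characters with denominator $\varpi^r$. Fractions with square denominators play a similar role in the variance computations over $\bZ$ in \cite{Hal, GMRR}.

Fix a nontrivial additive character of $\bF_q$. For $x \in \bF_q((1/t))$, let $\mathbf e(x)$ be its value on the coefficient of $t^{-1}$ in $x$. If $b/c$ is not a polynomial and $\deg c \leq j$, then
\begin{equation}\label{orth}
\sum_{f \in \cM_j}\mathbf e(bf/c)=0.
\end{equation}

\begin{proof}[Proof of Proposition \ref{sharp}]
Put $k := \lfloor h/r \rfloor+1$, so that $h<rk \leq h+r$ and $n \geq 3rk+5r$. Each $\varpi$ of degree $k$ is coprime to $g$. Choose $b_\varpi$ with $b_\varpi g \equiv 1$ modulo $\varpi^r$, and define $\mathbf e_\varpi(f) := \mathbf e(b_\varpi f/\varpi^r)$. For $\deg x<h$, we have $\mathbf e_\varpi(gx) = \mathbf e(x/\varpi^r)=1$. So $\mathbf e_\varpi$ is constant on each set $I(A,g,h)$. By \eqref{orth}, these functions and the constant function $1$ are orthonormal for the uniform probability measure on $\cM_n$.

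Define
$$c_\varpi := q^{-n}\sum_{\substack{f \in \cM_n \\ f \text{ $r$-free}}}\mathbf e_\varpi(f) = \sum_{\deg d \leq n/r}\mu(d)\,q^{-n}\sum_{v \in \cM_{n-r\deg d}}\mathbf e_\varpi(d^rv),$$
where $d$ is monic. For $\deg d \leq n/r-k$, the term indexed by $d$ is $\mu(d)|d|^{-r}$ if $\varpi \mid d$, and it is zero otherwise by \eqref{orth}. Hence $c_\varpi$ differs from
$$\sum_{\varpi \mid d}\mu(d)|d|^{-r} = -q^{-rk}\,\frac{1-q^{1-r}}{1-q^{-rk}}$$
by at most
$$2\sum_{\deg d>n/r-k}|d|^{-r} \leq 4q^{-(r-1)(2k+5)} \leq q^{-rk}/8.$$
Thus $|c_\varpi| \geq q^{-rk}/4$.

The sets $I(A,g,h)$ partition $\cM_n$, so the average of $E_r(A,g,h)\,\mathbf e_\varpi(A)$ over all $A \in \cM_n$ is $q^hc_\varpi$. There are at least $q^k/(2k)$ choices of $\varpi$. Bessel's inequality gives
$$q^{-n}\sum_{A \in \cM_n}|E_r(A,g,h)|^2 \geq \frac{q^k}{2k}\cdot\frac{q^{2h-2rk}}{16} \geq \frac{q^{k-2r}}{32k}.$$
We always have $|E_r(A,g,h)| \leq q^h$. So if $g$ is irreducible of degree $n-h$, the multiples of $g$ contribute at most $q^{3h-n} \leq q^{-8r}$ to the left side. This is at most half of the right side. In both cases, some $A$ coprime to $g$ therefore satisfies $|E_r(A,g,h)|^2 \geq q^{k-2r}/(64k)$. Since $h/r<k \leq h+1$, the proposition follows.
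\end{proof}

\end{document}
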